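# Clique Is Hard for Sum-of-Squares on Dense Random Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for $\ln^5 n\le k\le n/\ln^2 n$, sum-of-squares needs proofs of size $n^{k/\operatorname{polylog} n}$ to certify that an Erdős–Rényi graph of suitable density has no $k$-clique. The proofs may use twin variables, any degree and arbitrary real coefficients. The bound is tight up to the polylogarithmic factor in the exponent. It comes from a nearly optimal degree bound for the complementary problem. For every large enough $d\le n/\ln^4n$, sum-of-squares needs degree $\Omega(n/(d\ln^3d))$ to rule out independent sets of size $cn/(\sqrt d\ln d)$ in $\mathscr G(n,d/n)$. For constant $d$ this gives linear degree and size $2^{\Omega(n)}$, where only constant degree bounds were known.

## 1 Introduction

A first-moment calculation tells us that a random graph has no large clique, but it gives no certificate for the graph at hand. Exhaustive search rules out $k$-cliques in about $n^k$ steps. Spectral methods are much faster, but they succeed only when $k$ is far above the true clique number. It is widely believed that nothing substantially better than search works in between.

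Proof complexity allows this belief to be tested unconditionally, since a lower bound for a proof system applies to every algorithm whose reasoning the system captures. Atserias, Bonacina, de Rezende, Lauria, Nordström and Razborov [ABdRLNR21] proved an average-case bound of $n^{\Omega(k)}$ for regular resolution when $k\ll n^{1/4}$, and asked for extensions to stronger systems. For general resolution, exponential bounds for large $k$ appear in [BIS07, Pan21]. De Rezende, Potechin and Risse [dRPR23] obtained an optimal bound for Sherali–Adams with bounded coefficients. Results for the binary encoding are discussed in [dREGJR26].

These systems are not known to capture spectral or semidefinite algorithms. Sum-of-squares (SoS) does, and for this reason it has become the standard benchmark for average-case hardness. Its behaviour on clique is understood only at low degree. For $\mathscr G(n,1/2)$, Barak et al. [BHKKMP19] proved nearly tight bounds up to logarithmic degree. In denser graphs the cliques are larger, and one expects the required degree to grow with them.

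This regime is usually studied through independent sets in the complement $\mathscr G(n,d/n)$. There the independence number is $\Theta(n\ln d/d)$, while the spectral bound is $\Theta(n/\sqrt d)$. Jones, Potechin, Rajendran, Tulsiani and Xu [JPRTX21] showed, for $d\ge\log^2n$, that degree $D$ cannot certify a bound below $n/(\sqrt d\,D^{O(1)}\log n)$. Kothari, Potechin and Xu [KPX24] proved a bound of order $n/(\sqrt d\,D^4)$ for constant $d$ and $D$. Both statements become empty once $D$ exceeds a fixed power of $d$. As for proof size, [dRPR23] record that no non-trivial average-case bound for SoS was known.

**Our contributions.** We determine the degree up to polylogarithmic factors in $d$, and derive size lower bounds from it.

**Theorem 1.1 (Informal).** *For every large enough $d\le n/\ln^4n$, asymptotically almost surely SoS needs degree $\Omega(n/(d\ln^3d))$ to certify that $\mathscr G(n,d/n)$ has no independent set of size $cn/(\sqrt d\ln d)$. For constant $d$, such a proof has size $2^{\Omega(n)}$.*

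**Theorem 1.2 (Informal).** *Let $\xi>1$ be a constant and let $\ln^5n\le k\le n/\ln^2n$. Asymptotically almost surely SoS needs size $n^{k/(\ln n)^{4+o(1)}}$ to certify that $\mathscr G(n,n^{-2\xi/(k-1)})$ has no $k$-clique.*

Thus SoS improves on the spectral bound by at most a factor $O(\ln d)$ until its degree is close to that of exhaustive search. Linear degree bounds were known for random constraint satisfaction problems with pairwise uniform predicates [Gri01, Sch08, KMOW17]. To our knowledge, Theorem 1.1 is the first for independent sets in random graphs.

The results have two limitations. The size bound is superpolynomial only for $k\ge\operatorname{polylog}n$, so it says nothing about $\mathscr G(n,1/2)$. Also, we use the usual polynomial formulation with the constraint $\sum_vx_v\ge k$, and the bounds do not transfer automatically to the CNF encodings of [ABdRLNR21].

The proof does not construct a pseudo-expectation. Suppose that most graphs have a low-degree refutation. Its Gram matrices then form positive semidefinite functions of the graph, about which we know nothing. We hide most of the graph and average over the hidden part. Our main lemma says that the averaged matrices have square roots that are low-degree polynomials in the visible part, up to an exponentially small error. After truncation, the refutation is still a sum of squares, and it now has low degree in the graph. Low-degree polynomials cannot tell a random graph from one with a suitably planted independent set. The refutation therefore remains approximately valid at the planted solution, which is a contradiction.

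**Related work.** Replacing a positive semidefinite function by the square of a low-degree polynomial is an idea of Lee, Raghavendra and Steurer [LRS15]. Their degree is polynomial in the inverse error, whereas we need it to be logarithmic. Kothari and Lin [KL26] recently obtained exponential bounds for semidefinite relaxations of constraint satisfaction problems. We use none of their results and claim no priority for the general principle. Our induction in Schatten norms is modelled on matrix hypercontractivity [BRW08].

Comparing random and planted instances through low-degree polynomials comes from pseudo-calibration [BHKKMP19], and combining this with subsampling comes from [HKPRSS17]. Our planted model is a standard quiet planting (compare [BBKMW21]), analysed as in [HS17]. The passage from size to degree is the greedy argument of [CEI96], which has an SoS version in [AH19]. Bounding coefficients by means of genuine solutions is in the spirit of [RW17].

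**Paper outline.** Section 2 fixes notation, Section 3 gives upper bounds, and Section 4 states the lower bounds formally. Section 5 turns short refutations into certificates with controlled coefficients. Section 6 proves the square root lemma, and Section 7 uses it to show that random graphs have no such certificates. Section 8 lists open problems.

## 2 Preliminaries

For a graph $H$ and a vertex set $R$, let $N[R]$ consist of $R$ and all its neighbours. The complement of $H$ is $\overline H$. We identify a vertex set with its indicator vector $z$, and write $|z|=\sum_vz_v$ and $z_R=\prod_{v\in R}z_v$. We write $\binom n{\le j}=\sum_{i\le j}\binom ni$, which is at most $(en/j)^j$ for $1\le j\le n$.

**Probability.** A binomial variable $X$ with mean $\mu$ satisfies $\Pr[X\le\mu/2]\le e^{-\mu/8}$ and $\Pr[X\ge a]\le(e\mu/a)^a$. Let $\mathcal A$ be an event in a product of $m$ probability spaces, and let $\mathcal A_t$ be the set of points within Hamming distance $t$ of it. McDiarmid's inequality [McD89], applied to the distance from $\mathcal A$, gives
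$$\Pr[\mathcal A]\,(1-\Pr[\mathcal A_t])\le e^{-t^2/m}.\tag{2.1}$$

**Erasures and degree.** Let $0<\varepsilon\le1/2$ and let $h\in\{0,1\}^M$ be uniform. Obtain $y\in\{0,1,*\}^M$ by keeping each bit of $h$ independently with probability $\varepsilon$ and replacing it by $*$ otherwise. For a function $f$ of $h$, put $\bar f(y)=\mathbb E[f(h)\mid y]$.

Fix an orthonormal basis $\chi_0=1,\chi_1,\chi_2$ for the functions of one coordinate of $y$. Every function of $y$ has an expansion $b=\sum_\alpha\chi_\alpha b_\alpha$, where $\alpha\in\{0,1,2\}^M$ and $\chi_\alpha(y)=\prod_i\chi_{\alpha_i}(y_i)$. The *degree* $|\alpha|$ is the number of nonzero entries of $\alpha$, and $b^{=j}$, $b^{\le j}$ and so on denote the corresponding parts of $b$. For matrix-valued $b$ we put $\|b\|_p=(\mathbb E\|b(y)\|_F^p)^{1/p}$, with the Frobenius norm inside.

The function $\mathbb E[(-1)^{h_i}\mid y_i]$ has mean $0$ and variance $\varepsilon$. Hence for real-valued $f$,
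$$\|\bar f^{\,\ge j}\|_2\le\varepsilon^{j/2}\max|f|.\tag{2.2}$$
Each value of $y_i$ has probability at least $\varepsilon/2$. By hypercontractivity [O'D14, Theorem 10.21], every $b$ of degree at most $j$ satisfies
$$\|b\|_4\le\big(3\sqrt{2/\varepsilon}\big)^{j/2}\,\|b\|_2.\tag{2.3}$$
The matrix-valued case follows from the real one by Minkowski's inequality.

**Matrices.** All matrices are real, and psd means symmetric positive semidefinite. Let $0<\delta\le1$. On psd matrices, $A\mapsto A^\delta$ is operator monotone and $A\mapsto\operatorname{Tr}A^{1+\delta}$ is monotone and convex [Bha97]. Convexity gives
$$\operatorname{Tr}Y^{1+\delta}-\operatorname{Tr}A^{1+\delta}\le(1+\delta)\operatorname{Tr}\big(Y^\delta(Y-A)\big).\tag{2.4}$$

**Sum-of-squares and the clique system.** The system $\mathit{Clique}(G,k)$ has Boolean variables $x_v$ and twin variables $\bar x_v=1-x_v$. Its constraints are $x_ux_v=0$ for each non-edge $uv$ of $G$, and $|x|-k\ge0$. An *SoS refutation* consists of two sums of squares $\sigma_0,\sigma_1$ of real polynomials in these variables such that
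$$1+\sigma_0(x)+\sigma_1(x)\,(|x|-k)=0\quad\text{for every clique }x\text{ of }G.\tag{2.5}$$
Equivalently, the left-hand side lies in the ideal generated by the equations.

The *degree* of the refutation is the largest degree of a squared polynomial. Its *size* is the number of distinct monomials in the squared polynomials. Neither the ideal multipliers nor the coefficients are charged, so our lower bounds also hold for the usual, larger measures.

## 3 Graphs That Are Easy for Sum-of-Squares

We first record the upper bounds against which our results should be measured.

**Proposition 3.1.** *If $G$ has $n$ vertices and clique number $\omega<k$, then $\mathit{Clique}(G,k)$ has a refutation of size at most $\binom n{\le\omega}$, and one of degree at most $\omega$.*

*Proof.* For a clique $T$ let $m_T=\prod_{v\in T}x_v\prod_{v\notin T}\bar x_v$. Then $\sigma_0=0$ and $\sigma_1=\sum_Tm_T^2/(k-|T|)$ satisfy (2.5). For the degree bound, expand each $m_T$ in the variables $x_v$ and drop all monomials that are not cliques. ∎

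For $H\sim\mathscr G(n,d/n)$ with $d$ large, degree $O(n\ln d/d)$ therefore suffices asymptotically almost surely whenever $\mathit{Clique}(\overline H,k)$ is unsatisfiable. Moreover, the Lovász number of $H$ is $O(n/\sqrt d)$ [Coj05], so constant degree suffices when $k$ is a large enough multiple of $n/\sqrt d$.

## 4 Random Graphs Are Hard for Sum-of-Squares

**Theorem 4.1.** *There are absolute constants $c>0$ and $d_0$ with the following property. Let $d_0\le d\le n/\ln^4n$ and $H\sim\mathscr G(n,d/n)$. With probability at least $1-\exp(-cn/(d\ln^2d))$, for every positive integer $k\le cn/(\sqrt d\ln d)$, every SoS refutation of $\mathit{Clique}(\overline H,k)$ has*
$$\text{degree at least }\frac{cn}{d\ln^3d}\qquad\text{and size at least }\exp\Big(\frac{cn}{d^2\ln^6d}\Big).$$

By Section 3, the range of $k$ is optimal up to a factor $O(\ln d)$, and the degree is optimal up to a factor $O(\ln^4d)$. The size bound is strongest when $d$ is small. For other densities it pays to pass to a subgraph first.

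**Theorem 4.2.** *There is an absolute constant $C$ with the following property. Let $G\sim\mathscr G(n,p)$ and $L=k(1-p)$, and suppose that $C\le L\le\sqrt k$ and $CkL\ln^2L\le n$. With probability at least $1-\exp(-k^{1/3})$, every SoS refutation of $\mathit{Clique}(G,k)$ has size at least*
$$\exp\Big(\frac{k}{CL^3\ln^8L}\Big).$$

In the setting of Theorem 1.2 we have $L=(2\xi+o(1))\ln n$, so that theorem follows. The graph then has no $k$-clique asymptotically almost surely, and Proposition 3.1 gives a refutation of size at most $n^k$.

*Proof of Theorem 4.2 from Theorem 4.1.* Let $a=9/c^2$ and take $C$ much larger than $a$ and $d_0$. Put $n'=\lceil akL\ln^2L\rceil\le n$ and $d=(1-p)n'$. Setting all variables outside a fixed set of $n'$ vertices to $0$ does not increase size. The complement of the remaining graph is distributed as $\mathscr G(n',d/n')$.

We have $aL^2\ln^2L\le d\le2aL^2\ln^2L$ and $\ln d\le3\ln L$. Hence
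$$\frac{cn'}{\sqrt d\ln d}=\frac{c\sqrt d}{\ln d}\cdot\frac kL\ge k.$$
Also $n'\le k^2$, so $d/n'=L/k\le k^{-1/2}\le1/\ln^4n'$. Theorem 4.1 therefore applies, and substituting $n'/d=k/L$ in its bounds gives the claim. ∎

The rest of the paper proves Theorem 4.1. From now on we speak of independent sets of $H$ instead of cliques of $\overline H$.

## 5 Short Refutations Yield Bounded Certificates

Our argument makes small approximation errors, and large coefficients could amplify them. Rescaling a refutation controls its coefficients, but may make the constant $1$ in (2.5) negligible. We therefore give up that constant and normalize at a point.

**Definition 5.1 (Certificate).** A *$(K,D,W)$-certificate* for a graph $H$ consists of two lists of multilinear polynomials of degree at most $D$, without twin variables, whose sums of squares $\sigma_0$ and $\sigma_1$ satisfy:

1. $\sigma_0(z)+\sigma_1(z)(|z|-K)=0$ for every independent set $z$ of $H$;
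2. $\sigma_0(\emptyset)+\sigma_1(\emptyset)\ge1$;
3. the squares of all coefficients of all listed polynomials sum to at most $W$.

Setting variables to $0$ shows that every induced subgraph of $H$ inherits a certificate with the same parameters.

**Lemma 5.2.** *Let $H$ have $n$ vertices, and let $D\ge1$ and $1\le k\le K\le n-2D$ be integers. Suppose $\mathit{Clique}(\overline H,k)$ has a refutation of degree at most $D$, or of size at most $\exp(D^2/2n)$. Then for some $R$ with $|R|\le2D$, the graph $H-N[R]$ has a $(K,D,W)$-certificate with $W=(n+1)16^D\binom n{\le D}$.*

*Proof.* We may assume that no monomial mentions a vertex twice. Call a monomial *fat* if it has more than $D$ literals.

While fat monomials remain, some literal occurs in at least a $(D+1)/2n$ fraction of them. Set this literal to $0$, and set $x_u=0$ for all unassigned neighbours $u$ of its vertex. By the size assumption, no fat monomial survives $D$ such steps. Let $R_1$ be the set of vertices chosen in these steps. If the refutation has degree at most $D$, then $R_1$ is empty. The unassigned vertices induce $H_1=H-N[R_1]$.

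Expand the twin variables, and delete all monomials that are not independent sets of $H_1$. This changes no value on an independent set. Add the constant polynomial $1$ to the list for $\sigma_0$, and collect both lists into one vector-valued polynomial $P$ of degree at most $D$.

Let $R_2$ maximize $\|P(R_2)\|$ among the independent sets of $H_1$ of size at most $D$. Rescale so that $\|P(R_2)\|=1$. By Möbius inversion, every coefficient vector of $P$ has norm at most $2^D$. Now set the vertices of $R_2$ to $1$ and their neighbours in $H_1$ to $0$. Each new coefficient vector is a sum of at most $2^D$ old ones, so it has norm at most $4^D$. The new value at $\emptyset$ has norm $1$.

Let $R=R_1\cup R_2$, and let $a\le2D$ be the number of vertices set to $1$. These vertices, together with any independent set $z$ of $H-N[R]$, are independent in $H$. So for every such $z$,
$$\sigma_0(z)+\sigma_1(z)(|z|+a-k)=0.$$
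Replace $\sigma_0$ by $\sigma_0+(a+K-k)\sigma_1$. Since $0\le a+K-k\le n$, this gives the certificate. ∎

Certificates also survive changes at a few vertices. This will let us turn a constant probability bound into an exponentially small one.

**Lemma 5.3.** *Let $H$ and $H'$ be graphs on the same vertices, and suppose that $H-T=H'-T$ for a set $T$ of $K$ vertices. If $H$ has a $(K,D,W)$-certificate, then $H'$ has a $(2K,D+1,(2K+1)W)$-certificate.*

*Proof.* Set the variables of $T$ to $0$ in the certificate. For every independent set $z$ of $H'$, the resulting polynomials satisfy
$$0=\sigma_0+\sigma_1\,(|z\setminus T|-K)=\sigma_0+\sum_{v\in T}(1-z_v)^2\sigma_1+\sigma_1\,(|z|-2K).$$
Absorb the middle term into $\sigma_0$. Multiplying a polynomial by $1-z_v$ doubles the sum of its squared coefficients. ∎

## 6 Erasures Yield Low-Degree Square Roots

This section is independent of the clique problem.

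**Lemma 6.1.** *Let $0<\delta\le1$, $0<\varepsilon\le\delta/4$ and $\lambda=\delta/(4\varepsilon)$. Let $B$ map $\{0,1\}^M$ to psd $r\times r$ matrices of trace at most $W$. Then there is a matrix-valued function $b$ on $\{0,1,*\}^M$ such that $b(y)^\top b(y)=\bar B(y)$ for all $y$, and for all $j$,*
$$\|b^{=j}\|_2^2\le W\Big(r\,2^j\binom Mj\Big)^{\delta}\lambda^{-j}.$$

We do not take $b$ to be the symmetric square root of $\bar B$. Instead we take square roots one coordinate at a time, and record the Fourier coefficients found so far in a larger matrix. The following claim is the step for one coordinate.

**Claim 6.2.** *Let $M=1$, and write $\bar B(y)^{1/2}=c_0+\chi_1(y)c_1+\chi_2(y)c_2$ with symmetric matrices $c_i$. Then*
$$\operatorname{Tr}\big(c_0^2+\lambda c_1^2+\lambda c_2^2\big)^{1+\delta}\le\mathbb E_h\operatorname{Tr}B(h)^{1+\delta}.$$

*Proof.* Put $A=\mathbb E_hB(h)=\bar B(*)$, $V=c_1^2+c_2^2$ and $X_h=B(h)^{1/2}-A^{1/2}$. Orthonormality gives $c_0^2+V=A$, and also
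$$V\preceq V+(c_0-A^{1/2})^2=\mathbb E_y\big(\bar B(y)^{1/2}-A^{1/2}\big)^2=\varepsilon\,\mathbb E_hX_h^2.$$
Since $X_h^2\preceq2(B(h)+A)$, it follows that $V\preceq4\varepsilon A$.

The matrix in the claim is $Y=A+(\lambda-1)V$. Thus $Y\preceq2A$, and so $Y^\delta\preceq2A^\delta$. By (2.4),
$$\operatorname{Tr}Y^{1+\delta}-\operatorname{Tr}A^{1+\delta}\le4\lambda\operatorname{Tr}(A^\delta V)\le\delta\,\mathbb E_h\operatorname{Tr}(A^\delta X_h^2).\tag{6.1}$$

For real $s,t\ge0$ we have
$$\delta s^\delta(\sqrt t-\sqrt s)^2\le t^{1+\delta}-s^{1+\delta}-(1+\delta)s^\delta(t-s).\tag{6.2}$$
This is clear for $s=0$, and by homogeneity it remains to check $s=1$. There $t^{1+\delta}\ge t+\delta t\ln t$, so the right-hand side is at least $\delta(t\ln t-t+1)$. The bound $t\ln t\ge2t-2\sqrt t$ then gives (6.2).

Let $(s_i,u_i)$ and $(t_j,v_j)$ be orthonormal eigensystems of $A$ and $B(h)$. Then $\langle u_i,X_hv_j\rangle=(\sqrt{t_j}-\sqrt{s_i})\langle u_i,v_j\rangle$. Summing (6.2) for the pairs $(s_i,t_j)$ with weights $\langle u_i,v_j\rangle^2$ yields
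$$\delta\operatorname{Tr}(A^\delta X_h^2)\le\operatorname{Tr}B(h)^{1+\delta}-\operatorname{Tr}A^{1+\delta}-(1+\delta)\operatorname{Tr}\big(A^\delta(B(h)-A)\big).$$
The last term has mean zero over $h$. Combining this with (6.1) proves the claim. ∎

*Proof of Lemma 6.1.* We show by induction on $M$, for all $r$ and all psd-valued $B$, that there is a $b$ with $b^\top b=\bar B$ and
$$\operatorname{Tr}\Big(\sum_\alpha\lambda^{|\alpha|}b_\alpha b_\alpha^\top\Big)^{1+\delta}\le\mathbb E_h\operatorname{Tr}B(h)^{1+\delta}.\tag{6.3}$$
For $M=0$ take $b=B^{1/2}$.

For $M\ge1$ write $h=(h_1,h')$ and $y=(y_1,y')$. For each fixed $h'$, apply Claim 6.2 to the first coordinate, and form the $r\times3r$ matrix
$$C(h')=\big[\,c_0\ \ \sqrt\lambda\,c_1\ \ \sqrt\lambda\,c_2\,\big].$$
Put $B'=C^\top C$. It has the same nonzero eigenvalues as $CC^\top$, so the claim gives
$$\operatorname{Tr}B'(h')^{1+\delta}\le\mathbb E_{h_1}\operatorname{Tr}B(h_1,h')^{1+\delta}.$$

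Let $b'(y')$ be given by the induction hypothesis for $B'$. Let $J(y_1)$ be the $3r\times r$ matrix obtained by stacking $I$, $\lambda^{-1/2}\chi_1(y_1)I$ and $\lambda^{-1/2}\chi_2(y_1)I$. Define $b(y)=b'(y')J(y_1)$. Since $C(h')J(y_1)=\mathbb E[B\mid y_1,h']^{1/2}$, we get
$$b^\top b=\mathbb E[J^\top C^\top CJ\mid y]=\bar B(y).$$
Moreover $b'_{\alpha'}=[\,b_{0\alpha'}\ \ \sqrt\lambda\,b_{1\alpha'}\ \ \sqrt\lambda\,b_{2\alpha'}\,]$. Hence the left-hand side of (6.3) is the same for $b$ and $b'$, which completes the induction.

Finally, let $Z_j=\sum_{|\alpha|=j}b_\alpha b_\alpha^\top$. Each $b_\alpha$ has $r$ columns, so $Z_j$ has rank at most $r2^j\binom Mj$. By (6.3) and monotonicity, $\operatorname{Tr}Z_j^{1+\delta}\le(W\lambda^{-j})^{1+\delta}$. Hölder's inequality gives
$$\|b^{=j}\|_2^2=\operatorname{Tr}Z_j\le(\operatorname{rank}Z_j)^{\delta/(1+\delta)}\,W\lambda^{-j},$$
and the lemma follows. ∎

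## 7 Random Graphs Almost Surely Have No Bounded Certificates

Let $\gamma>0$ be a sufficiently small absolute constant, and let $d_0$ be sufficiently large in terms of $\gamma$. Put
$$\varepsilon=\frac\gamma{\ln^2d},\qquad\theta=\frac\gamma{\sqrt d\ln d},\qquad\ell=\Big\lfloor\frac{\gamma^2n}{d\ln^2d}\Big\rfloor,\qquad D=\Big\lfloor\frac{\gamma^3n}{d\ln^3d}\Big\rfloor,$$
$$\Delta=D+1,\qquad K=\lfloor\theta n/16\rfloor,\qquad m=\lceil n/2\rceil,\qquad r=\binom n{\le2\Delta+1}.$$
Since $d\le n/\ln^4n$, we have $\ell\ge\gamma^2\ln^2n-1$ and $D\ge\gamma^3\ln n-1\ge3$. Also $r\le(en/3D)^{3D}\le d^{6D}$. These estimates give
$$r\le e^{7\gamma\ell},\qquad n\le e^{\gamma\ell},\qquad16^D\le e^{\gamma\ell},\qquad5\Delta\le\ell,\qquad\frac{20e\,dn}{\varepsilon\ell}\le d^3.\tag{7.1}$$

**Lemma 7.1.** *A graph sampled from $\mathscr G(m,d/n)$ has a $(2K,\Delta,e^\ell)$-certificate with probability at most $1/2$.*

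*Proof of Theorem 4.1 from Lemma 7.1.* Let $W=(n+1)16^Dr$, so that $(2K+1)W\le e^\ell$ by (7.1). View $\mathscr G(m,d/n)$ as a product of $m$ spaces, where the $v$th coordinate lists the edges from $v$ to earlier vertices. Let $\mathcal A$ be the event of having a $(K,D,W)$-certificate. Lemmas 5.3 and 7.1 give $\Pr[\mathcal A_K]\le1/2$. By (2.1),
$$\Pr[\mathcal A]\le2e^{-K^2/m}\le2e^{-\ell/300}.$$

Now let $H\sim\mathscr G(n,d/n)$, and fix $R$ with $|R|\le2D$. The number of neighbours of $R$ outside $R$ is binomial with mean at most $2Dd\le2\gamma^3n$. So except with probability $2^{-n/4}$, at least $m$ vertices lie outside $N[R]$. Conditioned on the edges meeting $R$, the first $m$ of these vertices induce a sample of $\mathscr G(m,d/n)$.

Hence the probability that $H-N[R]$ has a $(K,D,W)$-certificate for some such $R$ is at most
$$r\big(2^{-n/4}+2e^{-\ell/300}\big)\le e^{-\ell/400}.$$
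Outside this event, Lemma 5.2 shows that for every $k\le K$, every refutation has degree greater than $D$ and size greater than $\exp(D^2/2n)$. This is the theorem, for a small enough $c$. ∎

It remains to prove Lemma 7.1. Suppose that the probability in it exceeds $1/2$.

**The null and planted distributions.** We sample the graph in two stages. First take $S\sim\mathscr G(m,2d/n)$, and let $M$ be its number of edges. Then take a uniform $h\in\{0,1\}^{E(S)}$, and let $H$ consist of the edges $e$ with $h_e=1$. Thus $H\sim\mathscr G(m,d/n)$. Fixing $S$ leaves only $O(dn)$ random bits, which is what keeps factors of $\ln n$ out of our bounds.

Let $y$ be the erased version of $h$. Its law is the *null distribution*, and all norms and inner products refer to it.

For the *planted distribution*, choose $x\in\{0,1\}^m$ with independent coordinates of mean $\theta$. Put
$$\beta=\frac\theta{1-\theta},\qquad\varphi_v=\frac{x_v-\theta}{1-\theta}\in\{1,-\beta\},\qquad g(s)=\frac2\varepsilon\mathbf 1[s=0]-1.$$
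Then $\mathbb E\varphi_v=0$, $\mathbb E\varphi_v^2=\beta$, $\mathbb Eg(y_e)=0$ and $\mathbb Eg(y_e)^2\le2/\varepsilon$. Given $x$, let $y$ have density
$$\prod_{uv\in E(S)}\big(1+\varphi_u\varphi_v\,g(y_{uv})\big)$$
with respect to the null distribution. Each factor is nonnegative because $\beta\le\varepsilon/2$. If $x_u=x_v=1$, the factor vanishes unless $y_{uv}=0$. So in the planted distribution,
$$y_e=0\quad\text{for every edge }e\text{ of }S\text{ inside }x.\tag{7.2}$$

Write $\mathbb E^*$ for planted expectations. Let $\Lambda^x$ be the part of the above density of degree at most $2\ell$ in $y$, and put $\Lambda_R=\mathbb E_x[x_R\Lambda^x]$. For every $f$ of degree at most $2\ell$,
$$\mathbb E^*[f(y)\mid x]=\langle f,\Lambda^x\rangle,\qquad\mathbb E^*[x_Rf(y)]=\langle f,\Lambda_R\rangle.\tag{7.3}$$

**Claim 7.2.** *We have $\mathbb E_S\|\Lambda_\emptyset-1\|_2^2\le140\gamma$, and $\mathbb E_S\|\Lambda_R\|_2^2\le2$ for every $R$.*

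*Proof.* Let $\tau=(2d/n)(2/\varepsilon)$. The functions $\prod_{e\in F}g(y_e)$ are orthogonal, so
$$\mathbb E_S\|\Lambda_R\|_2^2\le\sum_{j\le2\ell}\tau^j\sum_{|F|=j}\Big(\mathbb E_x\Big[x_R\prod_{uv\in F}\varphi_u\varphi_v\Big]\Big)^2,$$
where $F$ ranges over edge sets of the complete graph. For $\Lambda_\emptyset-1$ the same holds without the term $j=0$.

Let $x'$ be an independent copy of $x$, and put $\Psi=\sum_v\varphi_v\varphi'_v$. Expanding $\mathbb E[x_Rx'_R\Psi^{2j}]$ gives a sum of squares, one for each sequence of $2j$ vertices. Each $F$ of size $j$ arises from $2^jj!$ sequences. So the inner sum above is at most $\mathbb E[\Psi^{2j}]/(2^jj!)$.

The summands of $\Psi$ are independent, have mean $0$ and variance $\beta^2$, and lie in $[-1,1]$. Hence $\mathbb E\cosh(u\Psi)\le\exp(u^2m\beta^2)$ for $|u|\le1$. Taking $u^2=j/(j+m\beta^2)$ for $j\ge1$ gives
$$\mathbb E\Psi^{2j}\le(2j)!\,e^j\Big(\frac{j+m\beta^2}j\Big)^j.$$
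Since $(2j)!/j!\le(2j)^j$, the $j$th term is at most $(e\tau(2\ell+m\beta^2))^j$. Finally $2\ell\tau\le8\gamma$ and $\tau m\beta^2\le16\gamma$, so this term is at most $(66\gamma)^j$. Summing over $j$ proves the claim. ∎

With probability at least $1/3$ over $S$, the graph $H$ has a certificate with conditional probability at least $1/4$. By Markov's inequality, we can fix such an $S$ for which also
$$M\le20dn,\qquad\|\Lambda_\emptyset-1\|_2\le\frac18,\qquad\sum_{|R|\le2\Delta+1}\|\Lambda_R\|_2\le7r.\tag{7.4}$$
Indeed, each of the first two conditions fails with probability at most $1/20$. So does the condition $\sum_R\|\Lambda_R\|_2^2\le40r$, which implies the third.

**Truncating the certificates.** Let $a(z)=(z_R)_{|R|\le\Delta}$ be the vector of monomials. For each $h$ such that $H$ has a certificate, choose one, and scale it down so that $\sigma_0(\emptyset)+\sigma_1(\emptyset)=1$. Let $B_0(h)$ and $B_1(h)$ be its Gram matrices, so that $\sigma_i(z)=a(z)^\top B_i(h)a(z)$. For all other $h$ put $B_0(h)=B_1(h)=0$. These matrices are psd, have dimension at most $r$, and satisfy $\operatorname{Tr}B_0+\operatorname{Tr}B_1\le e^\ell$.

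Apply Lemma 6.1 to $B_0$ and to $B_1$ with $\delta=1/(3\ln d)$, so that $\lambda=\ln d/(12\gamma)$. Call the resulting functions $b_0$ and $b_1$. Define
$$\tilde B_i=(b_i^{\le\ell})^\top b_i^{\le\ell},\qquad\tilde\sigma_i(y,z)=a(z)^\top\tilde B_i(y)a(z),\qquad\tilde\sigma=\tilde\sigma_0+\tilde\sigma_1.$$
Each $\tilde\sigma_i$ is nonnegative and has degree at most $2\ell$ in $y$.

**Claim 7.3.** *For $i=0,1$ we have $\|b_i^{\le\ell}\|_4\le2e^{\ell/2}$ and $\|\bar B_i-\tilde B_i\|_2\le e^{-19\ell}$.*

*Proof.* Drop the index $i$. For $j>\ell$, (7.1) and (7.4) give $2^j\binom Mj\le(2eM/\ell)^j\le e^{j/\delta}$. So Lemma 6.1 yields $\|b^{=j}\|_2^2\le e^{2\ell}(e/\lambda)^j$. We have
$$3\sqrt{2/\varepsilon}\cdot e/\lambda\le140\sqrt\gamma\le e^{-42}.$$
By (2.3), $\|b^{=j}\|_4\le e^{\ell-21j}$, and summing over $j>\ell$ gives $\|b^{>\ell}\|_4\le e^{-20\ell}$.

For every $y$ we have $\|b(y)\|_F^2=\operatorname{Tr}\bar B(y)\le e^\ell$, so the first bound follows. The second follows from Hölder's inequality and the identity $\bar B-\tilde B=b^\top b^{>\ell}+(b^{>\ell})^\top b^{\le\ell}$. ∎

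**Evaluating at the planted solution.** For $t\in[0,1]$, let $z^t$ be obtained from the planted set $x$ by keeping each element independently with probability $t$. Given $x$, this choice is independent of $y$. Put
$$\tilde I(y,z)=\tilde\sigma_0(y,z)+\tilde\sigma_1(y,z)\,(|z|-2K).$$

**Claim 7.4.** *For every $t\in[0,1]$ we have $|\mathbb E^*\tilde I(y,z^t)|\le e^{-16\ell}$.*

*Proof.* Write $\tilde I=\sum_{|R|\le2\Delta+1}\tilde I_R(y)z_R$ in multilinear form. Let $I_R(h)$ be the corresponding coefficients formed from $B_0(h)$ and $B_1(h)$. Both are given by the same linear form in the matrix entries, whose weights have absolute value at most $n$. On any pair of matrices, this form is therefore bounded by $nr\le e^\ell$ times the sum of their Frobenius norms. Thus $|I_R(h)|\le e^{2\ell}$, and by Claim 7.3,
$$\|\bar I_R-\tilde I_R\|_2\le2e^{-18\ell}.$$

By condition 1 of Definition 5.1 and Möbius inversion, $I_R(h)=0$ whenever $R$ is independent in $H$. Order the edges of $S$ inside $R$, and split according to the first one that belongs to $H$. This gives
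$$I_R(h)=\sum_{e\in E(S),\,e\subseteq R}h_e\,J_e(h),$$
where $J_e$ does not depend on $h_e$ and $|J_e|\le e^{2\ell}$. Hence $\bar I_R=\sum_e\bar h_e\bar J_e$, where $\bar h_e=\mathbb E[h_e\mid y_e]$ vanishes when $y_e=0$.

Put $\hat I_R=\sum_e\bar h_e\,\bar J_e^{\,<2\ell}$. It has degree at most $2\ell$, and (2.2) gives
$$\|\bar I_R-\hat I_R\|_2\le n^2e^{2\ell}\varepsilon^\ell\le e^{-18\ell}.$$
By (7.2), $x_R\hat I_R(y)=0$ on the support of the planted distribution. Using (7.3) and (7.4), we conclude that
$$|\mathbb E^*\tilde I(y,z^t)|=\Big|\sum_Rt^{|R|}\langle\tilde I_R-\hat I_R,\Lambda_R\rangle\Big|\le3e^{-18\ell}\cdot7r\le e^{-16\ell}.\qquad∎$$

For $t\ge1/2$ the set $z^t$ almost always has more than $2K$ elements. Both terms of $\tilde I$ are then nonnegative, so both must be small.

**Claim 7.5.** *For every $t\in[1/2,1]$ we have $\mathbb E^*\tilde\sigma(y,z^t)\le2e^{-16\ell}$.*

*Proof.* For all $y$ and $z$,
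$$\tilde\sigma\le\tilde I+(2K+1)\,\tilde\sigma_1\,\mathbf 1[\,|z|\le2K\,].$$
The size $|z^t|$ is binomial with mean at least $\theta n/4\ge4K$. So it is at most $2K$ with probability at most $e^{-\theta n/32}$.

Next, $\tilde\sigma_1(y,z)\le rF(y)$, where $F=\|b_1^{\le\ell}\|_F^2$. The function $F$ has degree at most $2\ell$, and $\|F\|_2\le4e^\ell$ by Claim 7.3. For every $x$, (7.1) and (7.4) give
$$\|\Lambda^x\|_2^2\le\binom M{\le2\ell}(2/\varepsilon)^{2\ell}\le d^{6\ell}.$$
By (7.3), the error term therefore has planted expectation at most
$$(2K+1)\,r\cdot4e^\ell\,d^{3\ell}\,e^{-\theta n/32}.$$
This is at most $e^{-16\ell}$, because $\theta n\ge\sqrt d\,\ell\ln d/\gamma$. Now apply Claim 7.4. ∎

**The contradiction.** We extrapolate to $t=0$, where the certificates were normalized. Fix $x$ and $y$. We have $\tilde\sigma(y,z)=\|P(z)\|^2$ for a vector-valued multilinear polynomial $P$ of degree at most $\Delta$. So $Q(t)=\mathbb E\,P(z^t)$ is a polynomial in $t$ of degree at most $\Delta$, and $Q(0)=P(\emptyset)$.

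Interpolate $Q$ at the points $t_j=\frac12+\frac j{2\Delta}$ for $0\le j\le\Delta$. The absolute values of the Lagrange weights at $0$ sum to at most
$$\sum_j\frac{(2\Delta)^\Delta}{j!\,(\Delta-j)!}\le(4e)^\Delta.$$
Since $(4e)^{2\Delta}\le e^{5\Delta}\le e^\ell$, Jensen's inequality gives
$$\|P(\emptyset)\|^2\le e^\ell\sum_j\mathbb E\|P(z^{t_j})\|^2.$$
Taking planted expectations and applying Claim 7.5,
$$\mathbb E^*\tilde\sigma(y,\emptyset)\le2(\Delta+1)e^{-15\ell}<\frac1{10}.\tag{7.5}$$

On the other hand, let $f(y)$ be the $(\emptyset,\emptyset)$ entry of $\bar B_0(y)+\bar B_1(y)$. By our normalization, $f(y)$ is the conditional probability that $H$ has a certificate. Thus $0\le f\le1$ and $\mathbb Ef\ge1/4$. Claim 7.3 gives $\|\tilde\sigma(\cdot,\emptyset)-f\|_2\le2e^{-19\ell}$. By (7.3) and (7.4),
$$\mathbb E^*\tilde\sigma(y,\emptyset)=\langle\tilde\sigma(\cdot,\emptyset),\Lambda_\emptyset\rangle\ge\mathbb Ef-\|\Lambda_\emptyset-1\|_2-4e^{-19\ell}>\frac1{10}.$$
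This contradicts (7.5). Lemma 7.1 is proved, and with it Theorems 4.1 and 4.2. ∎

## 8 Concluding Remarks

We have shown that on dense random graphs, SoS cannot rule out cliques much faster than exhaustive search, measured either by degree or, near the clique threshold, by size.

The main open problem is the exact bound $n^{\Omega(k)}$, in particular for $k=O(\log n)$. We lose polylogarithmic factors mostly in Lemma 5.2. A monomial that excludes half of the vertices has huge degree, yet it is hard to remove by a restriction. An optimal bound will probably have to handle such monomials directly.

A second question is whether the results extend to the CNF encodings of [ABdRLNR21], or to the equation $|x|=k$. Our treatment of large coefficients uses the fact that subsets of cliques are cliques, and these encodings do not allow passing to subsets.

Finally, Lemma 6.1 makes no reference to graphs. It would be interesting to see whether it yields linear degree bounds for colouring random graphs, and whether the factor $\ln d$ in the range of $k$ can be removed.
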